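\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,esint}
\usepackage[hidelinks]{hyperref}

\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\cM{\mathcal M}
\def\cD{\mathcal D}
\def\hh{\mathsf h}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\sys}{sys}
\DeclareMathOperator{\SR}{SR}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemm}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\title{The local Loewner inequality on $T^n$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove Loewner's inequality $\sys^n\leq\gamma_n^{n/2}\vol$ for all Riemannian metrics on $T^n$ that are $C^0$-close to the densest flat metric, in every dimension $n\geq 3$ in which the Hermite constant $\gamma_n$ is known, namely $n\leq 9$ and $n=24$.

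This follows from a Riemannian version of Voronoi's theorem, valid in all dimensions, which decides up to a borderline case which flat tori are local maxima of the systolic ratio. As applications, we obtain strict local maxima on every $T^n$, and extreme lattices whose tori are not local maxima.
\end{abstract}

\maketitle

\section{Introduction}

One of the oldest questions in systolic geometry asks which metrics on a torus have the largest systolic ratio
$$\SR(g)=\frac{\sys(g)^n}{\vol(g)}.$$
Here $\sys(g)$ is the length of the shortest non-contractible loop. Around 1949, Loewner showed that on $T^2$ the answer is the flat hexagonal metric (see \cite{CrokeKatz}).

Gromov \cite{Gromov83} proved that $\SR$ is bounded on $T^n$ for every $n$. Maximizing it over flat metrics is the lattice packing problem, and the maximum is $\gamma_n^{n/2}$, where $\gamma_n$ is the Hermite constant. The $n$-dimensional form of Loewner's inequality is therefore
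\begin{equation}\label{loewner}
\sys(g)^n\leq \gamma_n^{n/2}\vol(g).
\end{equation}
The problem of deciding which metrics satisfy \eqref{loewner} belongs to the program of Berger \cite{Berger} and Gromov \cite{Gromov83}. El Mir and Lafontaine \cite{EL1,EL2} record as open the question of whether flat metrics are optimal on $T^3$, and they show that flat metrics are not optimal on the other closed flat $3$-manifolds.

Two positive results are classical. Loewner's argument gives \eqref{loewner} for metrics conformal to a flat one (see \cite{Bavard}). The work of Burago--Ivanov \cite{BI} and Gromov \cite{Gromov99} gives it for all metrics if $\sys(g)$ is replaced by the stable systole. The stable systole can be smaller than $\sys(g)$, even for metrics arbitrarily close to a flat one, so this does not imply \eqref{loewner}.

The local form of the problem asks whether \eqref{loewner} holds near the best flat metric. The corresponding question near Zoll metrics, such as the round metric on $\mathbb{RP}^n$, has been studied with contact geometry \cite{APB,AB}. Those methods need all geodesics to be closed. For tori, we know of no earlier answer in any dimension $n\geq 3$ and in any topology.

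Our first result solves the local problem in all the dimensions where the best flat metric is known. It holds in the $C^0$ topology, so no control on derivatives or curvature is required.

\begin{thm}\label{main}
Let $3\leq n\leq 9$ or $n=24$, and let $g_0$ be the flat metric on $T^n$ given by the densest lattice
$$A_3,\ D_4,\ D_5,\ E_6,\ E_7,\ E_8,\ \Lambda_9,\ \text{or the Leech lattice}.$$
There is $\varepsilon>0$ such that every Riemannian metric $g$ with $|g-g_0|_{C^0}<\varepsilon$ satisfies
$$\sys(g)^n\leq \gamma_n^{n/2}\vol(g).$$
Equality holds only if $g$ is isometric to a constant multiple of $g_0$.
\end{thm}

We express a conclusion of this type, namely $\SR(g)\leq\SR(g_0)$ on a $C^0$-neighborhood with equality only for metrics homothetic to $g_0$, by saying that $g_0$ is a \emph{strict $C^0$-local maximum}.

Theorem \ref{main} comes from a criterion that applies to every lattice $\Lambda\subset\R^n$. Scale $\Lambda$ so that its minimal vectors have length one, and let $\cM$ be the set of these vectors. A subset $R\subset\cM$ is \emph{perfect} if no nonzero quadratic form vanishes on it. Numbers $\lambda_v\geq0$, $v\in R$, are \emph{eutactic weights} if
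\begin{equation}\label{eutaxy}
\sum_{v\in R}\lambda_v\,v\otimes v=I.
\end{equation}
Voronoi's theorem (see \cite[Chapter 3]{Martinet}) says that $\R^n/\Lambda$ is a local maximum of $\SR$ among flat metrics if and only if $\cM$ is perfect and has positive eutactic weights. Such lattices are called \emph{extreme}.

Non-flat perturbations impose one more condition. Let $\theta$ be a unit vector and $S$ a symmetric matrix. We call $(\theta,S)$ \emph{$R$-admissible} if
$$S\theta=0\quad\text{and}\quad S(v,v)=0\ \text{ for all }v\in R\cap\theta^\perp,$$
and we set
$$\cD_\lambda(\theta,S)=\sum_{v\in R,\ v\cdot\theta\neq0}\lambda_v\left(\frac{|Sv|^2}{2}+\frac{S(v,v)^2}{8(v\cdot\theta)^2}\right)+\frac{(\tr S)^2}{8}-\frac{|S|^2}{4}.$$

\begin{thm}\label{criterion}
Let $n\geq3$ and let $g_0$ be the flat metric on $\R^n/\Lambda$.
\begin{itemize}
\item[(i)] Suppose some perfect set $R\subset\cM$ has positive eutactic weights $\lambda$ with $\cD_\lambda(\theta,S)>0$ for all $R$-admissible pairs with $S\neq0$. Then $g_0$ is a strict $C^0$-local maximum of $\SR$.
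\item[(ii)] Suppose $g_0$ is a local maximum of $\SR$ in the smooth topology. Then $\cM$ has eutactic weights $\lambda$ with $\cD_\lambda(\theta,S)\geq0$ for all $\cM$-admissible pairs.
\end{itemize}
\end{thm}

A lattice as in (ii) is extreme. So for $R=\cM$ the two conditions differ only in the strictness of the inequalities. We verify (i) for two families.

\begin{cor}\label{families}
Let $n\geq3$. The flat torus $\R^n/\Lambda$ is a strict $C^0$-local maximum of $\SR$ if $\cM$ contains either
\begin{itemize}
\item an irreducible root system of rank $n$, or
\item a spherical $6$-design.
\end{itemize}
\end{cor}

The first case includes $A_n$ and $D_n$, so every $T^n$ carries a strict local maximum. To our knowledge, these are the first local maxima of $\SR$ found on an aspherical manifold of dimension at least three. The second case includes the Barnes--Wall lattices of dimension at least $8$ \cite{NRS} and the extremal even unimodular lattices of dimension $0$ or $8$ modulo $24$ \cite{Venkov}. It is a Riemannian counterpart of Venkov's theorem that a lattice whose minimal vectors form a $4$-design is extreme.

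The new condition does not follow from Voronoi's conditions.

\begin{thm}\label{hamming}
For every $n=2^m-1\geq15$ there is an extreme lattice in $\R^n$ whose flat torus is not a local maximum of $\SR$ in the smooth topology.
\end{thm}

Nothing like this happens for the stable systole. The argument of \cite{BI} compares $g$ with the flat metric defined by the John ellipsoid of its stable norm, so it makes every extreme lattice a local maximum of the stable systolic ratio.

All these results are local. We make no claim about \eqref{loewner} for metrics far from $g_0$.

\subsection{Remarks about the proofs}

The starting point is the method that Marques, Neves, and Sun \cite[Section 4]{MNS} use to prove local rigidity of the codimension-one stable norm of a flat torus. They expand to second order the volume and the average size of optimally bent competitors. They then sum over finitely many weighted directions and compare the two expansions one Fourier mode at a time. A one-sided inequality for the unbent competitors controls the constant mode. We apply this scheme to loops, with the eutactic weights.

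Two difficulties are new. First, the directions in \cite{MNS} can be chosen almost uniformly distributed, while here the lattice prescribes them. A Fourier mode can be constant along most of the minimal vectors, and then it cannot be used to shorten those loops. This is why the answer depends on the lattice.

Second, the cubic errors in \cite{MNS} are absorbed by interpolation with high derivatives, which we do not have. We avoid derivatives of the metric by taking as competitors the \emph{preimages} of closed geodesics under a map. Slicing by a map to a torus, and using the harmonic map for this purpose, are familiar in systolic geometry \cite{Gromov83,BK}. Here the map is corrected separately for each minimal vector. The harmonic map need not be injective, and we control this with the rigidity estimate of Friesecke--James--M\"uller \cite{FJM}. See Section \ref{idea} for an outline.

Theorem \ref{criterion}(i) is proved in Section \ref{sec.max}, and Corollary \ref{families} and Theorem \ref{main} in Section \ref{sec.lattices}. Theorems \ref{criterion}(ii) and \ref{hamming} are proved in Section \ref{sec.nonmax}. The perturbations used there are sums of tensors that each depend on one linear coordinate, in the spirit of the examples in \cite[Section 5]{MNS} and \cite{Nguyen}.

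\section{Notation}

Throughout, $n\geq3$, the minimal vectors of $\Lambda$ have length one, and $T=\R^n/\Lambda$. Metrics are smooth. We identify symmetric $2$-tensors with symmetric matrices and use the Hilbert--Schmidt norm. For $v\in\Lambda=\pi_1(T)$, let $\ell_g(v)$ be the least $g$-length of a loop in the class $v$.

Integrals over $T$, the measure $|X|$ of a set, and the norms $\|\cdot\|_p$ refer to the Haar probability measure. Fourier series are indexed by the dual lattice $\Lambda^*$. When $\xi\in\Lambda^*\setminus\{0\}$ is the frequency, we write $\theta=\xi/|\xi|$.

The differential of $Y:T\to\R^n$ is the matrix $dY=(\partial_jY^i)$, and $z\otimes\theta$ is the matrix $z\theta^{t}$. The adjugate of a matrix $N$ is $\adj N$, so that $N\adj N=(\det N)I$.

In Section \ref{sec.max}, the constants $C$, and those implicit in $O(\cdot)$, depend only on $\Lambda$, $R$, and $\lambda$.

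We will use the expansion
\begin{equation}\label{det}
\sqrt{\det(I+A)}=1+\tfrac12\tr A+V(A)+O(|A|^3),\qquad V(A)=\tfrac18(\tr A)^2-\tfrac14|A|^2.
\end{equation}

\subsection{Analytic tools}

We use four standard results. Here $B\subset\R^n$ is a ball and $2B$ is the concentric ball of twice the radius.

\begin{itemize}
\item[(A1)] \emph{Geometric rigidity} \cite[Theorem 3.1]{FJM}. For $u\in W^{1,2}(B,\R^n)$ there is $Q\in SO(n)$ with
$$\int_B|du-Q|^2\leq C(n)\int_B\dist^2(du,SO(n)).$$

\item[(A2)] \emph{Meyers' estimate} \cite{Meyers,CP}. Given $2<p<\infty$, there is $\varepsilon(n,p)>0$ such that, if $|\sigma-I|\leq\varepsilon(n,p)$ and $\dv(\sigma\nabla u)=\dv f$ on $2B$, then
$$\Big(\fint_B|\nabla u|^p\Big)^{1/p}\leq C(n,p)\Big[\Big(\fint_{2B}|\nabla u|^2\Big)^{1/2}+\sup_{2B}|f|\Big].$$

\item[(A3)] \emph{Calder\'on--Zygmund inequality} \cite[Chapter VII]{SW}. A Fourier multiplier on $T$ that is a smooth function of $\xi/|\xi|$, and vanishes at $\xi=0$, is bounded on $L^p$ for $1<p<\infty$.

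\item[(A4)] \emph{Lipschitz truncation} \cite[Section 6.6]{EG}, \cite[Appendix]{FJM}. For $Y_0\in W^{1,4}(T,\R^n)$ there is a Lipschitz map $Y_1:T\to\R^n$ with $|dY_1|\leq1$ and $|\{Y_1\neq Y_0\}|\leq C(\Lambda)\|dY_0\|_4^4$.
\end{itemize}

\section{Proof of Theorem \ref{criterion}(i)}\label{sec.max}

Given a metric $g$ on $T$, let $F:(T,g)\to(T,g_0)$ be the harmonic map homotopic to the identity. That is, $F(x)=x+X(x)$, where $X:T\to\R^n$ is the smooth mean-zero solution of the linear equations
\begin{equation}\label{harmonic}
\dv(\sigma\nabla F^i)=0,\qquad \sigma=\sqrt{\det g}\,g^{-1},\qquad i=1,\dots,n.
\end{equation}
Set
$$e=\dist\big(dF\,g^{-1/2},SO(n)\big),\qquad E=\|e\|_2.$$
If $E=0$, then $F$ is a local isometry of degree one, and hence an isometry. We prove the following quantitative statement, which uses only the classes in $R$.

\begin{thm}\label{quantitative}
Let $R$ and $\lambda$ be as in Theorem \ref{criterion}(i). There are $\varepsilon,\kappa_0>0$ such that, if $|g-g_0|_{C^0}\leq\varepsilon$ and $\ell_g(v)\geq1$ for all $v\in R$, then
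$$\vol(g)\geq(1+\kappa_0E^2)\vol(g_0).$$
\end{thm}

Theorem \ref{criterion}(i) follows by applying this to $\sys(g)^{-2}g$, since $\sys(g)\to1$ as $|g-g_0|_{C^0}\to0$.

\subsection{Basic idea}\label{idea}

This subsection is only motivation. Suppose
$$g=g_0+\sqrt2\cos(2\pi\xi\cdot x)S+K,\qquad S\theta=0,$$
where $S$ is small and $K$ is a constant tensor of size $|S|^2$. The relative change of volume is about $\frac12\tr K+V(S)$.

If $v\cdot\theta=0$, a straight loop in the class $v$ can be translated to where the cosine has either sign. So $\ell_g(v)\geq1$ forces $S(v,v)$ to vanish to leading order, and then it forces $K(v,v)\geq0$. If $v\cdot\theta\neq0$, the loop can be shortened by bending, and $\ell_g(v)\geq1$ forces
$$\frac{K(v,v)}2\geq\frac{|Sv|^2}{2}+\frac{S(v,v)^2}{8(v\cdot\theta)^2}.$$
Summing with the weights $\lambda_v$ shows that the relative change of volume is at least $\cD_\lambda(\theta,S)$.

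To expand the length of a bent loop one has to differentiate $g$. However, if the loops are the preimages of straight loops under a map $\Phi$, their average length is $\int|\adj(d\Phi)v|_g$. The integrand involves $g$ and $d\Phi$ only at one point. We choose $d\Phi-I$ to be a singular integral of $h=g-g_0$, so that the cubic error is at most $C\|h\|_\infty\|h\|_2^2$.

The second-order gain does not see the part of $h$ that comes from a change of coordinates. So we first remove that part, using $F$.

\subsection{Preliminaries}

We begin with the slicing inequality.

\begin{lemm}\label{slicing}
Let $v\in\cM$, let $\Phi:T\to T$ be smooth and homotopic to the identity, and set $W=\adj(d\Phi)v$. Then $\int W=v$ and, for every metric $g$,
$$\int_T|W|_g\geq\min\{\ell_g(v),\,2\sys(g)\}.$$
\end{lemm}

\begin{proof}
Let $\omega$ be the Euclidean volume form. Then $\iota_W\omega=\Phi^*(\iota_v\omega)$. This form is closed and cohomologous to $\iota_v\omega$. Wedging with constant $1$-forms and integrating gives $\int W=v$.

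Let $\pi:T\to T'$ be the quotient by the circle subgroup in the direction $v$. Its fibers have length one, so $T$ and $T'$ have the same Euclidean volume. The form $\iota_W\omega$ is the pullback of the volume form of $T'$ by $\pi\circ\Phi$. Hence $W$ is tangent to the fibers $\Gamma_p=(\pi\circ\Phi)^{-1}(p)$, and $|W|$ is the Euclidean Jacobian of $\pi\circ\Phi$. By the coarea formula, $\int_T|W|_g$ is the average over $p\in T'$ of the $g$-length of $\Gamma_p$.

If $p$ is a regular value, $\Gamma_p$ is a finite union of oriented loops. Their classes add up to $v$, because $\pi\circ\Phi$ is homotopic to $\pi$. Either exactly one of these loops is non-contractible, and it lies in the class $v$, or at least two of them are non-contractible.
\end{proof}

The function $e$ need not be uniformly small. The next lemma shows that its large values carry little of its $L^2$ norm. The proof is a stopping-time argument of the type used in \cite{CP}.

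\begin{lemm}\label{tail}
If $|g-g_0|_{C^0}\leq\varepsilon$ and $\varepsilon$ is small, then
$$\int_Te^n\leq C\varepsilon^{n-2}E^2.$$
\end{lemm}

\begin{proof}
We have $|\sigma-I|\leq C\varepsilon$. Testing \eqref{harmonic} against $X^i$ gives $\|dX\|_2\leq C\varepsilon$, and so $E\leq C\varepsilon$. Put $r_0=1/30$, so that balls of radius at most $10r_0$ embed in $T$. Choose $t=C_1\varepsilon$, with $C_1\geq1$ depending only on $\Lambda$, so that $\fint_Be^2<t^2$ for every ball $B$ with radius in $[r_0,10r_0]$.

If $e(x)>t$, there is a largest $r<r_0$ with $\fint_{B(x,r)}e^2=t^2$. By the Vitali covering lemma there are disjoint balls $B_j$ of this kind such that the balls $5B_j$ cover $\{e>t\}$. By construction,
$$\fint_{B_j}e^2=t^2,\qquad\fint_{10B_j}e^2\leq t^2.$$

Since $\dist(dF,SO(n))\leq Ce+C\varepsilon$, (A1) gives $Q_j\in SO(n)$ such that $u=F-Q_jx$ satisfies $\fint_{10B_j}|du|^2\leq Ct^2$. Each component of $u$ solves an equation $\dv(\sigma\nabla u^i)=\dv f^i$ with $|f^i|\leq C\varepsilon$. Therefore (A2), with $p=n$, gives $\fint_{5B_j}|du|^n\leq Ct^n$. As $e\leq C|du|+C\varepsilon$,
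$$\int_{5B_j}e^n\leq Ct^n|B_j|=Ct^{n-2}\int_{B_j}e^2.$$
Sum over $j$, and use $e^n\leq t^{n-2}e^2$ on $\{e\leq t\}$.
\end{proof}

From now on $\eta>0$ is a small number, to be fixed at the end, and $g$ satisfies the hypotheses of Theorem \ref{quantitative} with
$$\varepsilon=\eta^4.$$
All constants are independent of $\eta$. We may assume $E>0$. We now push $g$ forward by $F$, after discarding the set where this is not possible.

\begin{prop}\label{transfer}
There is a measurable symmetric $2$-tensor $h$ on $T$ with
$$|h|\leq C\eta,\qquad C^{-1}E\leq\|h\|_2\leq CE,$$
such that
\begin{equation}\label{t.vol}
\frac{\vol(g)}{\vol(g_0)}=\int_T\sqrt{\det(I+h)}+O(\eta E^2).
\end{equation}
Moreover, for every smooth $Y:T\to\R^n$ with $|dY|\leq1$ and every $v\in R$,
\begin{gather}
1\leq\int_T|\adj(I-dY)v|_{g_0+h}+C\eta E^2,\label{t.length}\\
\Big|\int_T\big\langle h-\tfrac12(\tr h)I,\,dY\big\rangle\Big|\leq C\eta E^2+C\eta E\|dY\|_2.\label{t.gauge}
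\end{gather}
\end{prop}

\begin{proof}
Set
$$Z=\{e>\eta\},\qquad\Omega=T\setminus F^{-1}(F(Z)).$$
Outside $Z$ we have $\frac12\leq\det dF\leq2$. Thus every $y\notin F(Z)$ is a regular value, and all its preimages count positively. Since $F$ has degree one, $F:\Omega\to T\setminus F(Z)$ is a bijection.

The area formula and the degree formula give
$$|F(Z)|\leq\int_Z|\det dF|,\qquad\int_{T\setminus\Omega}\det dF=|F(Z)|.$$
It follows that $\frac12|(T\setminus\Omega)\setminus Z|\leq2\int_Z|\det dF|$. We have $|dF|\leq C(1+e)$ everywhere, and $1+e\leq2e/\eta$ on $Z$. By Lemma \ref{tail},
\begin{equation}\label{bad}
\begin{aligned}
|F(Z)|+\int_{T\setminus\Omega}(1+e)^n&\leq C\int_Z(1+e)^n\\
&\leq C\eta^{-n}\varepsilon^{n-2}E^2\leq C\eta E^2.
\end{aligned}
\end{equation}
The last step uses $3n-8\geq1$.

Define $h=0$ on $F(Z)$, and
$$I+h(F(x))=\big(dF\,g^{-1}dF^{t}\big)^{-1}(x)\quad\text{for }x\in\Omega.$$
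Thus $g_0+h=F_*g$ on $F(\Omega)$. On $\Omega$ the matrix $N=dF\,g^{-1/2}$ has positive determinant, so $e=|(NN^{t})^{1/2}-I|$ there. As $e\leq\eta$ on $\Omega$, this gives
$$C^{-1}e\leq|h\circ F|\leq Ce\quad\text{on }\Omega.$$
Also $\int_{T\setminus\Omega}e^2\leq C\eta E^2$ by \eqref{bad}. The bounds on $h$ follow.

Each of the other three statements is obtained by changing variables on $\Omega$ and applying \eqref{bad} to the rest. For \eqref{t.vol}, we use that on $\Omega$
$$\sqrt{\det g}=\det dF\,\sqrt{\det(I+h)}\circ F.$$

For \eqref{t.length}, apply Lemma \ref{slicing} to $\Phi=(\mathrm{id}-Y)\circ F$. The lower bound in that lemma is at least one, because $2\sys(g)\geq1$ for small $\varepsilon$. With $W=\adj(I-dY)v$ we have $\adj(d\Phi)v=\adj(dF)(W\circ F)$. On $\Omega$, the $g$-norm of this vector is
$$\det dF\cdot|W|_{g_0+h}\circ F.$$
Elsewhere it is at most $C(1+e)^{n-1}$.

For \eqref{t.gauge}, test \eqref{harmonic} against $Y^i\circ F$ and sum over $i$. This gives
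$$\int_T\langle dF\,\sigma\,dF^{t},\,dY\circ F\rangle=0.$$
On $\Omega$ we have $dF\,\sigma\,dF^{t}=\det dF\cdot\tilde\sigma\circ F$, where
$$\tilde\sigma=\sqrt{\det(I+h)}\,(I+h)^{-1}=I-\big(h-\tfrac12(\tr h)I\big)+O(|h|^2).$$
Elsewhere the integrand is at most $C(1+e)^2$ in absolute value. Hence $\int_T\langle\tilde\sigma,dY\rangle=O(\eta E^2)$. To finish, use $\int dY=0$ and $\int|h|^2|dY|\leq C\eta E\|dY\|_2$.
\end{proof}

The maps $Y$ will be built from $h$. By a \emph{symbol} we mean a smooth odd map $m$ from the unit sphere to the space of real linear maps from symmetric matrices to $\R^n$. Given a symbol, define $U_m$ by
$$\widehat{U_m}(0)=0,\qquad\widehat{U_m}(\xi)=\big(m(\theta)\widehat h(\xi)\big)\otimes\theta.$$

\begin{lemm}\label{test}
For every symbol $m$ we have $\|U_m\|_2\leq CE$, and there is a smooth $Y:T\to\R^n$ with
$$|dY|\leq1,\qquad\|dY-U_m\|_2\leq C\eta E,\qquad\int_T|dY|^3\leq C\eta E^2.$$
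Here $C$ also depends on $m$.
\end{lemm}

\begin{proof}
We have $U_m=dY_0$, where $\widehat{Y_0}(\xi)=m(\theta)\widehat h(\xi)/(2\pi i|\xi|)$ for $\xi\neq0$ and $\widehat{Y_0}(0)=0$. The map $Y_0$ is real because $m$ is odd. By (A3),
$$\|U_m\|_2\leq CE,\qquad\|U_m\|_4^4\leq C\|h\|_4^4\leq C\eta^2E^2.$$

Take $Y_1$ from (A4) and put $Z_1=\{Y_1\neq Y_0\}$. Then $|Z_1|\leq C\eta^2E^2$, and $dY_1=U_m$ almost everywhere outside $Z_1$. Therefore
\begin{align*}
\|dY_1-U_m\|_2^2&\leq2|Z_1|+2|Z_1|^{1/2}\|U_m\|_4^2\leq C\eta^2E^2,\\
\int_T|dY_1|^3&\leq|Z_1|+\|U_m\|_2\|U_m\|_4^2\leq C\eta E^2.
\end{align*}
Let $Y$ be a mollification of $Y_1$ at a sufficiently small scale.
\end{proof}

It remains to choose the symbols. For a symmetric matrix $A$, a matrix $U$, and a unit vector $v$, put $w=Uv-(\tr U)v$ and
\begin{equation}\label{q}
q_v(A,U)=\tfrac12\big(|w|^2-(v\cdot w)^2\big)+A(v,w)-\tfrac12A(v,v)\,v\cdot w-\tfrac18A(v,v)^2.
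\end{equation}
This quadratic form in $(A,U)$ is the second-order term of the integrand in \eqref{t.length}; see Appendix \ref{app.length}.

Given a unit vector $\theta$, every symmetric matrix $A$ decomposes uniquely as
\begin{equation}\label{split}
A=S+\theta\otimes\zeta+\zeta\otimes\theta,\qquad S\theta=0.
\end{equation}
Explicitly, $S=PAP$ with $P=I-\theta\otimes\theta$, and $\zeta=A\theta-\frac12A(\theta,\theta)\theta$.

\begin{lemm}\label{symbol}
There are $\kappa>0$ and symbols $m_v$, $v\in R$, such that for all $\theta$ and $A$,
$$V(A)-\sum_{v\in R}\lambda_v\,q_v\big(A,(m_v(\theta)A)\otimes\theta\big)\geq\kappa|S|^2,$$
where $S$ is given by \eqref{split}.
\end{lemm}

\begin{proof}
Write
$$c_v=v\cdot\theta,\qquad s_v=S(v,v),\qquad b_v=c_vSv-\tfrac12s_v\theta-\tfrac12s_vc_vv.$$
Since $S\theta=0$, we have $b_v\perp v$ and
\begin{equation}\label{b.norm}
|b_v|^2=c_v^2|Sv|^2+\tfrac14s_v^2(1-c_v^2).
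\end{equation}
For $\mu>0$ define
$$z_v=-\frac{b_v}{c_v^2+\mu},\qquad m_v(\theta)A=z_v-\zeta.$$
This is linear in $A$, and smooth and odd in $\theta$. By \eqref{q.symbol} in Appendix \ref{app.gauge},
$$q_v(S,z_v\otimes\theta)=\tfrac12c_v^2|z_v|^2+b_v\cdot z_v-\tfrac18s_v^2\leq-\frac{|b_v|^2}{2(c_v^2+\mu)}-\frac{s_v^2}{8}.$$
By the identity \eqref{gauge.identity} there, the left side of the desired inequality equals $V(S)-\sum\lambda_vq_v(S,z_v\otimes\theta)$. It is thus at least
$$\cD^\mu(\theta,S):=V(S)+\sum_{v\in R}\lambda_v\left(\frac{|b_v|^2}{2(c_v^2+\mu)}+\frac{s_v^2}8\right).$$

The function $\cD^\mu$ is continuous on the compact set
$$\mathcal K=\{(\theta,S):|\theta|=|S|=1,\ S\theta=0\},$$
and it is nondecreasing as $\mu$ decreases. We compute its limit as $\mu\to0$ from \eqref{b.norm}.

If $(\theta,S)$ is not $R$-admissible, some $v\in R$ has $c_v=0$ and $s_v\neq0$. As $\lambda_v>0$, the limit is $+\infty$. If $(\theta,S)$ is $R$-admissible, the terms with $c_v=0$ vanish and the limit is $\cD_\lambda(\theta,S)>0$.

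So the increasing family of open sets $\{\cD^\mu>0\}$ covers $\mathcal K$, and one of them is all of $\mathcal K$. Fix such a $\mu$ and let $\kappa=\min_{\mathcal K}\cD^\mu$. The lemma follows because $\cD^\mu$ is quadratic in $S$.
\end{proof}

\subsection{Proof of Theorem \ref{quantitative}}

\begin{proof}
Let $h$ be given by Proposition \ref{transfer}, and set
$$K=\widehat h(0),\qquad\delta=\frac{\vol(g)}{\vol(g_0)}-1,\qquad\delta_+=\max\{\delta,0\}.$$
For $\xi\neq0$, let $S_\xi$ and $\zeta_\xi$ be the components of $\widehat h(\xi)$ in \eqref{split}, extended complex linearly. From \eqref{det} and \eqref{t.vol},
\begin{equation}\label{volume}
\delta=\tfrac12\tr K+\int_TV(h)+O(\eta E^2).
\end{equation}

\emph{Step 1: the constant mode.} Taking $Y=0$ in \eqref{t.length} and using $\sqrt{1+a}\leq1+a/2$, we get $K(v,v)\geq-CE^2$ for every $v\in R$. On the other hand, by \eqref{eutaxy} and \eqref{volume},
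$$\sum_{v\in R}\lambda_vK(v,v)=\tr K\leq2\delta+CE^2.$$
The weights are positive, so $|K(v,v)|\leq C(\delta_++E^2)$ for every $v\in R$. Since $R$ is perfect, $|K|\leq C(\delta_++E^2)$. We also have $|K|\leq C\eta$, and therefore
\begin{equation}\label{zero.mode}
|K|^2\leq C\eta(\delta_++E^2).
\end{equation}

\emph{Step 2: the harmonic gauge.} Consider the symbol $m(\theta)A=A\theta-\frac12(\tr A)\theta$, and put
$$\rho_\xi=m(\theta)\widehat h(\xi)=\zeta_\xi-\tfrac12(\tr S_\xi)\theta.$$
By Parseval's identity,
$$\int_T\big\langle h-\tfrac12(\tr h)I,\,U_m\big\rangle=\sum_{\xi\neq0}|\rho_\xi|^2.$$
Applying \eqref{t.gauge} to the map $Y$ from Lemma \ref{test}, we find that this sum is at most $C\eta E^2$. Now $|\widehat h(\xi)|\leq C(|S_\xi|+|\rho_\xi|)$ and $E\leq C\|h\|_2$. So, for small $\eta$,
\begin{equation}\label{coercive}
E^2\leq C|K|^2+C\sum_{\xi\neq0}|S_\xi|^2.
\end{equation}

\emph{Step 3: the second-order comparison.} For $v\in R$, let $U_v=U_{m_v}$, where $m_v$ is given by Lemma \ref{symbol}. Let $Y_v$ be the corresponding map from Lemma \ref{test}.

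Insert $Y_v$ in \eqref{t.length} and expand the integrand using \eqref{length.expansion}. The term $v\cdot(W-v)$ integrates to zero by Lemma \ref{slicing}. The cubic terms integrate to $O(\eta E^2)$. Replacing $dY_v$ by $U_v$ in the quadratic term also costs $O(\eta E^2)$. We obtain
$$0\leq\tfrac12K(v,v)+\int_Tq_v(h,U_v)+C\eta E^2.$$
Multiply by $\lambda_v$, sum over $R$, and combine with \eqref{volume}. The terms linear in $K$ cancel by \eqref{eutaxy}, which leaves
$$\delta\geq\int_T\Big(V(h)-\sum_{v\in R}\lambda_vq_v(h,U_v)\Big)-C\eta E^2.$$
Use Parseval's identity, and apply Lemma \ref{symbol} to the real and imaginary parts of each $\widehat h(\xi)$ with $\xi\neq0$. This gives
$$\delta\geq\kappa\sum_{\xi\neq0}|S_\xi|^2-C|K|^2-C\eta E^2.$$

By \eqref{coercive} and \eqref{zero.mode}, there is $\kappa_1>0$, independent of $\eta$, such that
$$\delta+C\eta\,\delta_+\geq(\kappa_1-C\eta)E^2.$$
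Fix $\eta$ so small that all the previous estimates hold and $C\eta\leq\min\{1,\kappa_1/2\}$. Then $\delta>0$ and $\delta\geq\kappa_1E^2/4$.
\end{proof}

\section{Root systems and designs}\label{sec.lattices}

Corollary \ref{families} follows from Theorem \ref{criterion}(i) and the next two propositions. A root system contained in $\cM$ has all its roots of the same length, so it is of type $A$, $D$, or $E$.

\begin{prop}\label{roots}
Let $R\subset\cM$ be an irreducible root system of rank $n$. Then $R$ satisfies the hypothesis of Theorem \ref{criterion}(i), with equal weights.
\end{prop}

\begin{proof}
We use standard facts from \cite{Humphreys}. The Coxeter number $\hh=|R|/n$ equals $n+1$, $2n-2$, $12$, $18$, $30$ for $A_n$, $D_n$, $E_6$, $E_7$, $E_8$, respectively. The Weyl group acts irreducibly, so $\sum_{v\in R}v\otimes v=\hh I$. Thus $\lambda_v=1/\hh$ are eutactic weights.

The set $R$ is perfect. Indeed, the sum of the simple roots along any path in the Dynkin diagram is a root. If a quadratic form vanishes on $R$, induction on the length of the path shows that its bilinear form vanishes on every pair of simple roots.

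Let $(\theta,S)$ be $R$-admissible, with $S\neq0$. Choose simple roots so that $\theta$ lies in the closed dominant chamber. Then $R\cap\theta^\perp$ is the root system of a proper subdiagram of the Dynkin diagram. Let $R_1,\dots,R_k$ be its irreducible components, with spans $H_i$, ranks $r_i$, and Coxeter numbers $\hh_i$. The spaces $H_i$ are mutually orthogonal. Let $H_0$ be the orthogonal complement of their sum, and put $\hh_0=0$.

We claim that
\begin{equation}\label{coxeter}
\hh_i+\hh_j\leq\hh\quad\text{for }0\leq i<j\leq k.
\end{equation}
For $i=0$ this follows from $\sum_{R_j}v\otimes v\leq\sum_Rv\otimes v$. For $i\geq1$ we have $r_i+r_j\leq n-1$, and there are two cases.
\begin{itemize}
\item If $R=A_n$, both components are of type $A$. So $\hh_i+\hh_j=r_i+r_j+2\leq n+1=\hh$.
\item Otherwise each of the two components is of type $A$, $D$, or $E_6$, because its rank is at most $n-2$. For these types $\hh_i\leq2r_i$. So $\hh_i+\hh_j\leq2n-2\leq\hh$.
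\end{itemize}

Write $S$ in blocks $S_{ij}$ with respect to $\R^n=H_0\oplus\dots\oplus H_k$. For $i\geq1$ the form $S$ vanishes on the set $R_i$, which is perfect in $H_i$. So $S_{ii}=0$ for $i\geq1$. By \eqref{coxeter},
$$\sum_{v\in R\cap\theta^\perp}|Sv|^2=\sum_{i,j}\hh_i|S_{ij}|^2=\sum_{i<j}(\hh_i+\hh_j)|S_{ij}|^2\leq\frac{\hh}{2}|S|^2.$$
Since $\sum_R\lambda_v|Sv|^2=|S|^2$, it follows that
$$\sum_{v\cdot\theta\neq0}\lambda_v\frac{|Sv|^2}2\geq\frac{|S|^2}4.$$
Finally, $|v\cdot\theta|\leq1$ for all $v\in R$, and $S(v,v)=0$ on $R\cap\theta^\perp$. As $R$ is perfect,
$$\cD_\lambda(\theta,S)\geq\frac1{8\hh}\sum_{v\in R}S(v,v)^2>0.$$
\end{proof}

Recall that a finite subset of the unit sphere is a \emph{$6$-design} if every polynomial of degree at most $6$ has the same average over the subset as over the sphere.

\begin{prop}\label{designs}
Let $R\subset\cM$ be a spherical $6$-design. Then $R$ satisfies the hypothesis of Theorem \ref{criterion}(i), with equal weights.
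\end{prop}

\begin{proof}
The weights $\lambda_v=n/|R|$ are eutactic. Put $J=2|S|^2+(\tr S)^2$. The usual moments of the sphere give
$$\sum_{v\in R}\lambda_vS(v,v)^2=\frac{J}{n+2},\qquad\sum_{v\in R}\lambda_vS(v,v)^2(v\cdot\theta)^2=\frac{J}{(n+2)(n+4)}.$$
The first identity holds for every $S$ and shows that $R$ is perfect. The second holds when $S\theta=0$.

If $(\theta,S)$ is $R$-admissible and $S\neq0$, only vectors with $v\cdot\theta\neq0$ contribute to these sums. The Cauchy--Schwarz inequality gives
$$\sum_{v\cdot\theta\neq0}\lambda_v\frac{S(v,v)^2}{(v\cdot\theta)^2}\geq\frac{n+4}{n+2}\,J.$$
Hence
$$\cD_\lambda(\theta,S)\geq\Big(\frac{n+4}{n+2}-1\Big)\frac{|S|^2}4>0.$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The listed lattices attain $\gamma_n$. For $n\leq8$ this is due to Gauss, Korkine--Zolotarev, and Blichfeldt (see \cite{CS}). For $n=9$ it is due to Dutour Sikiri\'c--van Woerden \cite{DW}, and for $n=24$ to Cohn--Kumar \cite{CK}. Thus $\SR(g_0)=\gamma_n^{n/2}$, and it suffices to check that Corollary \ref{families} applies.

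For $n\leq8$ the minimal vectors form an irreducible root system. Up to scale,
$$\Lambda_9=D_9\cup\big(D_9+(\tfrac12,\dots,\tfrac12,0)\big).$$
This lattice has minimal squared length $2$, so its minimal vectors contain the roots of $D_9$. The minimal vectors of the Leech lattice form an $11$-design \cite{Venkov}.
\end{proof}

\section{Non-maximality}\label{sec.nonmax}

We now show that the shortening described in Section \ref{idea} is the only one available at second order. For an $\cM$-admissible pair $(\theta,S)$ and $v\in\cM$, put
$$G_v(\theta,S)=\begin{cases}|Sv|^2+\dfrac{S(v,v)^2}{4(v\cdot\theta)^2},&v\cdot\theta\neq0,\\[6pt]0,&v\cdot\theta=0.\end{cases}$$
With this notation, $\cD_\lambda(\theta,S)=V(S)+\frac12\sum_{v}\lambda_vG_v(\theta,S)$. Call $\theta$ \emph{rational} if it is parallel to a vector of $\Lambda^*$.

\begin{prop}\label{family}
Let $(\theta_k,S_k)$, $1\leq k\leq N$, be $\cM$-admissible pairs with $\theta_k$ rational. Let $\alpha_k\geq0$, and let $K$ be a symmetric matrix. There is a smooth tensor $h$ such that, as $\tau\to0^+$, the metrics $g_\tau=g_0+\tau h+\tau^2K$ satisfy
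\begin{align*}
\frac{\vol(g_\tau)}{\vol(g_0)}&=1+\tau^2\Big(\tfrac12\tr K+\sum_k\alpha_kV(S_k)\Big)+O(\tau^3),\\
\ell_{g_\tau}(v)^2&\geq1+\tau^2\Big(K(v,v)-\sum_k\alpha_kG_v(\theta_k,S_k)\Big)-O(\tau^3)\quad\text{for all }v\in\cM.
\end{align*}
The implicit constants depend on all the data.
\end{prop}

\begin{proof}
Choose successively positive multiples $\xi_k\in\Lambda^*$ of $\theta_k$, growing so fast that the numbers $|\xi_k|$ are distinct and, for each $v\in\cM$, the nonzero integers among the $|\xi_k\cdot v|$ are distinct. Set
$$h=\sum_kf_kS_k,\qquad f_k(x)=\sqrt{2\alpha_k}\cos(2\pi\xi_k\cdot x).$$
The functions $f_k$ are orthogonal and have mean zero, and $\|f_k\|_2^2=\alpha_k$. The volume formula follows from \eqref{det}.

Parametrize a shortest loop in the class $v$ on $[0,1]$, with constant $g_\tau$-speed. Write its lift as $x+tv+y(t)$, where $y$ is $1$-periodic with mean zero. In the rest of this proof, integrals and norms are taken over $[0,1]$, and $h$ and $f_k$ are evaluated at $x+tv$. Taylor's formula and Wirtinger's inequality give
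\begin{multline*}
\ell_{g_\tau}(v)^2\geq1+\tau^2K(v,v)+(1-C\tau)\|y'\|_2^2\\
+\tau\int\big(h(v,v)+2h(v,y')+(\nabla_yh)(v,v)\big)\,dt.
\end{multline*}
No smallness of $y$ is needed here, since $h$ and its first two derivatives are bounded.

We evaluate the last integral mode by mode. If $v\cdot\theta_k=0$, then $S_k(v,v)=0$ and $f_k$ is constant in $t$. As $\int y'=0$, this mode contributes nothing. If $v\cdot\theta_k\neq0$, then $\int f_k\,dt=0$ and
$$\nabla_yf_k=\frac{y\cdot\theta_k}{v\cdot\theta_k}\,\frac{df_k}{dt}.$$
After an integration by parts, the integral becomes $2\int\beta\cdot y'\,dt$, where
$$\beta=\sum_{k:\ v\cdot\theta_k\neq0}f_k\Big(S_kv-\frac{S_k(v,v)}{2\,v\cdot\theta_k}\,\theta_k\Big).$$
The frequencies in this sum are distinct, and $S_kv\perp\theta_k$. So
$$\|\beta\|_2^2=\sum_k\alpha_kG_v(\theta_k,S_k).$$
The length estimate now follows from
$$(1-C\tau)\|y'\|_2^2-2\tau\|\beta\|_2\|y'\|_2\geq-\frac{\tau^2\|\beta\|_2^2}{1-C\tau}.$$
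\end{proof}

\begin{proof}[Proof of Theorem \ref{criterion}(ii)]
Fix finitely many pairs as in Proposition \ref{family}. Suppose that $K$ and $\alpha_k\geq0$ satisfy
$$K(v,v)-\sum_k\alpha_kG_v(\theta_k,S_k)\geq0\quad\text{for all }v\in\cM.$$
Nonzero classes outside $\cM$ have $g_\tau$-length greater than one for small $\tau$. Hence $\sys(g_\tau)\geq1-O(\tau^3)$. Since $g_0$ is a local maximum, we must have
$$\tfrac12\tr K+\sum_k\alpha_kV(S_k)\geq0.$$
By Farkas' lemma, there are $\lambda_v\geq0$ and $\nu_k\geq0$ such that, identically in $K$ and $\alpha$,
$$\tfrac12\tr K+\sum_k\alpha_kV(S_k)=\sum_{v\in\cM}\frac{\lambda_v}2\Big(K(v,v)-\sum_k\alpha_kG_v(\theta_k,S_k)\Big)+\sum_k\nu_k\alpha_k.$$
Comparing coefficients shows that the $\lambda_v$ are eutactic weights and that $\cD_\lambda(\theta_k,S_k)=\nu_k\geq0$.

Eutactic weights add up to $n$, so they form a compact set. By the finite intersection property, a single $\lambda$ satisfies $\cD_\lambda\geq0$ for all admissible pairs with $\theta$ rational.

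Now let $(\theta,S)$ be any admissible pair. The orthogonal complement of $\cM\cap\theta^\perp$ contains $\theta$ and is spanned by vectors of $\Lambda^*$. So there are rational unit vectors $\theta'\to\theta$ with $\cM\cap\theta'^\perp=\cM\cap\theta^\perp$. Put $P'=I-\theta'\otimes\theta'$ and $S'=P'SP'$. Then $(\theta',S')$ is admissible, $S'\to S$, and $\cD_\lambda(\theta',S')\to\cD_\lambda(\theta,S)$. Hence $\cD_\lambda(\theta,S)\geq0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{hamming}]
Index the standard basis $\{e_i\}$ of $\R^n$ by the nonzero vectors $i\in\mathbb F_2^m$. Let $\Lambda$ be the rescaled Construction A lattice of the Hamming code \cite{CS}:
$$\Lambda=\tfrac1{\sqrt3}\Big\{x\in\Z^n:\sum_ix_i\,i=0\text{ in }\mathbb F_2^m\Big\}.$$
Call a triple $\{i,j,k\}$ of indices a \emph{line} if $i+j+k=0$. Two distinct indices lie on exactly one line. Each index lies on $r=(n-1)/2$ lines, and there are $n(n-1)/6$ lines in all. The minimal vectors are
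$$\tfrac1{\sqrt3}(\pm e_i\pm e_j\pm e_k),\qquad\{i,j,k\}\text{ a line}.$$

We first check that $\Lambda$ is extreme. Summing over signs shows that suitable equal weights are eutactic. Suppose a symmetric matrix $S$ vanishes on $\cM$ as a quadratic form. Varying the signs gives $S_{ij}=0$ for $i\neq j$, and $S_{ii}+S_{jj}+S_{kk}=0$ on every line. Adding the squares of the last equations gives
$$(r-1)\sum_iS_{ii}^2+(\tr S)^2=0.$$
So $S=0$, and $\cM$ is perfect. By Voronoi's theorem, $\Lambda$ is extreme.

Let $\lambda$ be any eutactic weights. They add up to $n$, so the eight minimal vectors of some line $\{i,j,k\}$ have total weight at most $6/(n-1)$. Take
$$\theta=e_k,\qquad S=e_i\otimes e_j+e_j\otimes e_i.$$
Only the vectors of this line have $S(v,v)\neq0$, and none of them is orthogonal to $\theta$. Thus $(\theta,S)$ is admissible.

No other line through $k$ contains $i$ or $j$. So only the vectors of our line contribute to $\cD_\lambda(\theta,S)$. For each of them,
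$$|Sv|^2=\tfrac23,\qquad S(v,v)^2=\tfrac49,\qquad(v\cdot\theta)^2=\tfrac13.$$
Since $\tr S=0$ and $|S|^2=2$,
$$\cD_\lambda(\theta,S)\leq\frac6{n-1}\Big(\frac13+\frac16\Big)-\frac12=\frac{7-n}{2(n-1)}<0.$$
By Theorem \ref{criterion}(ii), the flat torus is not a local maximum.
\end{proof}

\appendix

\section{Auxiliary formulas}

\subsection{Length expansion}\label{app.length}

Let $v$ be a unit vector, $A$ a symmetric matrix with $|A|\leq\frac12$, and $U$ a matrix with $|U|\leq1$. Put $W=\adj(I-U)v$. Then
\begin{equation}\label{length.expansion}
|W|_{g_0+A}=1+v\cdot(W-v)+\tfrac12A(v,v)+q_v(A,U)+O(|A|^3+|U|^3).
\end{equation}
All the terms are bounded, so it suffices to check this for small $A$ and $U$. With $u=W-v$ we have
$$|W|^2_{g_0+A}=1+\big(2v\cdot u+A(v,v)\big)+|u|^2+2A(v,u)+A(u,u).$$
Up to cubic terms, the square root is
$$1+v\cdot u+\tfrac12A(v,v)+\tfrac12|u|^2+A(v,u)-\tfrac18\big(2v\cdot u+A(v,v)\big)^2.$$
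Since $u=Uv-(\tr U)v+O(|U|^2)$, the quadratic terms in this expression agree with \eqref{q} up to a cubic error.

\subsection{Change of gauge}\label{app.gauge}

Fix unit vectors $\theta$ and $v$. Write $c=v\cdot\theta$, and let $z^\perp=z-(z\cdot v)v$. For $U=z\otimes\theta$, the vector $w$ in \eqref{q} is $cz-(\theta\cdot z)v$. Therefore
\begin{equation}\label{q.symbol}
q_v(A,z\otimes\theta)=\tfrac12c^2|z^\perp|^2+b(A)\cdot z-\tfrac18A(v,v)^2,
\end{equation}
where
$$b(A)=cAv-\tfrac12A(v,v)\theta-\tfrac12A(v,v)\,cv.$$
Note that $b(A)\perp v$.

Decompose $A$ as in \eqref{split}. Then
$$A(v,v)=S(v,v)+2c\,\zeta\cdot v,\qquad b(A)=b(S)+c^2\zeta^\perp.$$
Substituting in \eqref{q.symbol} gives
$$q_v\big(A,(z-\zeta)\otimes\theta\big)=q_v(S,z\otimes\theta)-\tfrac12c^2|\zeta|^2-c\,S(v,\zeta)+\tfrac12S(v,v)\,\theta\cdot\zeta.$$

Now let $v$ range over $R$. By \eqref{eutaxy},
$$\sum_v\lambda_v(v\cdot\theta)^2=1,\qquad\sum_v\lambda_v(v\cdot\theta)v=\theta,\qquad\sum_v\lambda_vS(v,v)=\tr S.$$
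Since $S\theta=0$, the weighted sum of the last three terms in the previous formula is
$$-\tfrac12|\zeta|^2+\tfrac12(\tr S)\,\theta\cdot\zeta.$$
This equals $V(A)-V(S)$, because $\tr A=\tr S+2\,\theta\cdot\zeta$ and $|A|^2=|S|^2+2|\zeta|^2+2(\theta\cdot\zeta)^2$. We conclude that, for any vectors $z_v$,
\begin{equation}\label{gauge.identity}
V(A)-\sum_{v\in R}\lambda_vq_v\big(A,(z_v-\zeta)\otimes\theta\big)=V(S)-\sum_{v\in R}\lambda_vq_v(S,z_v\otimes\theta).
\end{equation}

\end{document}
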